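\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{Th}{Theorem}[section]
\newtheorem{Le}[Th]{Lemma}
\newtheorem{Prop}[Th]{Proposition}
\newtheorem{Cor}[Th]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\B}{\mathbb B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cD}{\mathcal D}
\newcommand{\cV}{\mathcal V}
\newcommand{\cL}{\mathcal L}
\newcommand{\cH}{\mathcal H}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\dd}{\mathrm d}
\DeclareMathOperator{\var}{Var}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Sharp inequalities for conservative systems]{Sharp Poincar\'e and logarithmic Sobolev inequalities for unbounded conservative spin systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

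\begin{abstract}
We study independent $\R^d$--valued spins conditioned on their sum, with site--dependent potentials at bounded distance from convex functions. We show that the Poincar\'e constant is comparable to the largest one--site variance, and the logarithmic Sobolev constant to the largest one--site subgaussian constant, with factors depending only on $d$ and on the size of the perturbation. No smoothness, growth condition or uniform convexity is assumed. For a single semiconvex potential, either inequality holds uniformly in the size and the density if and only if the potential is a bounded perturbation of a uniformly convex function. We also obtain the exact order of the spectral gap of Ginzburg--Landau processes.
\end{abstract}

\maketitle

\section{Introduction and main results}

Let $N\ge2$, let $V_1,\dots,V_N$ be potentials on $\R^d$ and let $\rho\in\R^d$. The canonical measure with density $\rho$ is
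\begin{equation}\label{nu}
\nu(\dd\eta)\propto\exp\Big(-\sum_{i=1}^N V_i(\eta_i)\Big)\dd\eta
\quad\text{on}\quad
\Omega=\Big\{\eta\in(\R^d)^N:\ \sum_{i=1}^N\eta_i=N\rho\Big\}.
\end{equation}
Write $\cE(F)=\nu(|\nabla F|^2)$, where $\nabla$ is the Euclidean gradient along $\Omega$, and $\Ent_\nu(F)=\nu(F\log F)-\nu(F)\log\nu(F)$. The Poincar\'e constant $\gamma(\nu)$ and the logarithmic Sobolev constant $\alpha(\nu)$ are the least numbers such that
\[
\var_\nu(F)\le\gamma(\nu)\,\cE(F),\qquad \Ent_\nu(F^2)\le\alpha(\nu)\,\cE(F)
\]
for all bounded Lipschitz $F$. The same constants result from smooth functions on $(\R^d)^N$ and the full gradient, as in \cite{Cap}.

For $\omega\ge0$, let $\cV_\omega$ be the class of potentials $V=\varphi+\psi$ such that
\begin{itemize}
\item $\varphi:\R^d\to\R\cup\{+\infty\}$ is convex and $0<\int e^{-\varphi}<\infty$;
\item $\psi$ is a Borel function with $0\le\psi\le\omega$.
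\end{itemize}
We always assume that $N\rho$ lies in the interior of $\sum_i\{V_i<\infty\}$, which is no restriction for finite potentials. Set
\[
\kappa=\max_i\,\nu\big(|\eta_i-\nu(\eta_i)|^2\big),\qquad
\tau=\max_i\,\inf\Big\{t>0:\ \nu\big(e^{|\eta_i-\nu(\eta_i)|^2/t}\big)\le2\Big\}.
\]
Thus $\kappa\le\tau\le\infty$.

\begin{Th}\label{main}
There is $C=C(d,\omega)<\infty$ such that, for all $N$, $\rho$ and $V_i=\varphi_i+\psi_i\in\cV_\omega$,
\begin{equation}\label{maineq}
C^{-1}\kappa\le\gamma(\nu)\le C\kappa,\qquad C^{-1}\tau\le\alpha(\nu)\le C\tau .
\end{equation}
If $\delta>0$ and all the functions $\varphi_i-\frac\delta2|x|^2$ are convex, then $2\gamma(\nu)\le\alpha(\nu)\le C/\delta$.
\end{Th}

When all $V_i$ equal $V$ we denote the two constants by $\gamma(N,\rho)$ and $\alpha(N,\rho)$. Let $\mu_\rho$ be the probability measure with mean $\rho$ and density proportional to $e^{-V(x)+\lambda\cdot x}$, for the appropriate $\lambda$. Put $\sigma_\rho^2=\mu_\rho(|x-\rho|^2)$.

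\begin{Cor}\label{hom}
If $V\in\cV_\omega$ then $C^{-1}\sigma_\rho^2\le\gamma(N,\rho)\le C\sigma_\rho^2$ for all $N\ge2$ and all $\rho$, with $C=C(d,\omega)$.
\end{Cor}

Varadhan \cite{Var} asked for which $V$ the constant $\gamma(N,\rho)$ is bounded. The next theorem answers this for all potentials with Hessian bounded below, and for their bounded perturbations.

\begin{Th}\label{char}
Let $V:\R^d\to\R$ be a Borel function with $e^{-V}$ bounded and integrable. Suppose that $V+k|x|^2$ is at bounded distance from a convex function for some $k\ge0$. The following are equivalent:
\begin{enumerate}
\item[(i)] $\sup_{N,\rho}\alpha(N,\rho)<\infty$;
\item[(ii)] $\sup_{N,\rho}\gamma(N,\rho)<\infty$;
\item[(iii)] $\sup_\rho\gamma(2,\rho)<\infty$;
\item[(iv)] $V$ is the sum of a uniformly convex function and a bounded function.
\end{enumerate}
\end{Th}

The proof of Theorem \ref{main} starts from a random freezing of the spins. If site $i$ is left free with probability $e^{\psi_i(\eta_i)-\omega}$, then the conditional law of the free spins is exactly log--concave. The variance and entropy lost by freezing are controlled by two inequalities for the one--site marginals. These replace the spectral analysis of the operator $\mathcal K$ in \cite{Cap}. This settles the uniformly convex case. The general case is reduced to it by observing the spins through Gaussian noise.

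Several ingredients are borrowed. Controlling random pinning by one--site inequalities is the method of spectral independence and localization schemes \cite{ALO,CLV,CE}, and pinning that depends on the spin values appears in \cite{CFYZ}. The duality between product inequalities and subadditivity of entropy is from \cite{CLL,CC}. The use of symmetry in Section 3 is related to \cite{BC}. The passage from concentration to functional inequalities follows ideas of \cite{Mil,GRS}, and concentration was transferred from product to canonical measures in \cite{BM}.

\medskip

Let us compare with earlier results on these models, which concern $d=1$. Uniform inequalities for perturbed quadratic potentials were obtained in \cite{LPY,Cha,GOVW}. Caputo \cite{Cap} proved (ii) when $\varphi$ is uniformly convex, $\varphi''$ has polynomial growth, and $\psi,\psi',\psi''$ are bounded. Menz and Otto \cite{MO} proved (i) for uniformly convex $\varphi$ with $\psi$ and $\psi'$ bounded, and raised the question of site--dependent potentials. Arbitrary linear terms $a_i\eta_i$ were treated by Menz \cite{Menz} for perturbed quadratic potentials. Fathi and Menz \cite{FM} treated the superquadratic case with a constant depending on $\sup_i|a_i|$. The last assertion of Theorem \ref{main} removes every condition on the derivatives of $\psi$ and on the dependence on $i$. It also covers vector spins, an extension proposed in \cite{Cap}.

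Corollary \ref{hom} answers the question in \cite{Cap} of whether $\gamma(N,\rho)/\sigma_\rho^2$ is bounded without uniform convexity. For \emph{convex} $V$ much was known. Barthe and Wolff \cite{BW} treated gamma distributions, and Barthe and Cordero-Erausquin \cite{BC} reduced (ii) to a two--site condition. Barthe and Milman \cite{BM} obtained the estimate of Corollary \ref{hom} up to a logarithm when $V$ or $V'$ is Lipschitz, and without loss for $V=|x|$. They noted that the convex case would follow from the Kannan--Lov\'asz--Simonovits conjecture, which has now been proved; see \cite{BKL,BK}. The logarithmic Sobolev analogue for log--concave measures is the subject of \cite{OAI}. These results require log--concavity of $\nu$, which in general fails for $\psi\neq0$. We do not use them.

\medskip

Two comments indicate what is left open.

\smallskip
1. The factor $C(d,\omega)$ must be at least of order $e^{(d+1)\omega}$. Take $N=d+1$, $\rho=0$, and let $v_1,\dots,v_N$ be unit vectors forming a centered regular simplex. Let $\varphi_i$ vanish on a thin tube around $[-v_i,v_i]$ and be infinite elsewhere, and let $\psi_i=\omega\mathbf 1_{\{|x|\le1/2\}}$. As the tubes shrink, $\eta_i=tv_i$ for a single variable $t\in[-1,1]$, which has to cross a barrier of height $(d+1)\omega$. Our proof gives a much larger factor, and we have not determined the optimal one.

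\smallskip
2. The lower bound on the curvature in Theorem \ref{char} is used only in (iii)$\Rightarrow$(iv). We have no characterization of (ii) for arbitrary measurable potentials.

\medskip

Section 2 contains estimates for nearly log--concave densities, and Section 3 the inequalities for one--site marginals. Theorem \ref{main} is proved in Section 4, and Corollary \ref{hom} and Theorem \ref{char} in Section 5. Section 6 deals with the dynamics.

\section{Basic tools}

The letters $c,C$ denote positive constants that depend only on $d$ and $\omega$ and may change from line to line. We write $a\asymp b$ for $cb\le a\le Cb$, and $\B$ for the unit ball of $\R^d$. A probability density $e^{-V}$ with $V\in\cV_\omega$ is called \emph{$\omega$--log--concave}. Statements proved for $\omega$ will also be applied with $2\omega$ or $C$ in its place.

We use the Bakry--\'Emery criterion, the Holley--Stroock lemma, tensorization, and the exponential and Gaussian concentration implied by the two inequalities; see \cite{BGL}. We also use the entropy inequality $\nu(FG)\le\Ent_\nu(F)+\nu(F)\log\nu(e^G)$ for $F\ge0$, and Rothaus' lemma in the form
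\begin{equation}\label{roth}
\Ent_\nu(F^2)\le A\,\cE(F)+A'\nu(F^2)\ \ \text{for all }F
\quad\Longrightarrow\quad \alpha(\nu)\le A+(A'+2)\gamma(\nu).
\end{equation}
Finally, Bobkov \cite{Bob} proved that for a log--concave law on $\R^d$ and any $x_0$, the constants $\gamma$ and $\alpha$ are at most a universal multiple of
\begin{equation}\label{bob}
\E|X-x_0|^2\qquad\text{and}\qquad\inf\{t>0:\ \E e^{|X-x_0|^2/t}\le2\},
\end{equation}
respectively. By Holley--Stroock this extends to $\omega$--log--concave laws, with a factor $C$.

\begin{Le}\label{basic}
Let $f$ be $\omega$--log--concave with mean $m$ and covariance $\Sigma$, and put $E_f=\Sigma^{1/2}\B$. Then
\[
f(x)\le C(\det\Sigma)^{-1/2}e^{-c|\Sigma^{-1/2}(x-m)|}\ \text{ on }\R^d,\qquad
f\ge c\,(\det\Sigma)^{-1/2}\ \text{ on }m+cE_f .
\]
In particular $\{f\ge t\sup f\}\subset m+C\log(2/t)E_f$ for $0<t\le1$.
\end{Le}

\begin{proof}
Assume $m=0$ and $\Sigma=\Id$. There is a log--concave density $g$ with $e^{-\omega}g\le f\le e^\omega g$. Its mean is bounded and its covariance is comparable to $\Id$. The upper bound therefore follows from the classical one for isotropic log--concave densities (see \cite{LV}).

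For a unit vector $u$, the variable $u\cdot x$ has mean $0$, variance $1$ and bounded fourth moment under $f$. So there is $c_1>0$ such that every half--space $\{u\cdot x>c_1\}$ has $f$--mass at least $c_1$. For small $t=t(d,\omega)$, the convex set $\{g\ge t\}$ has $f$--mass greater than $1-c_1$. It meets all these half--spaces, hence contains $c_1\B$.
\end{proof}

Let $f$ be $\omega$--log--concave, or a convolution of such densities. Put
\[
\Lambda(\lambda)=\log\int e^{\lambda\cdot x}f(x)\,\dd x,\qquad
f_\lambda=e^{\lambda\cdot x-\Lambda(\lambda)}f,\qquad
I_f(x)=\sup_\lambda\{\lambda\cdot x-\Lambda(\lambda)\}.
\]
Tilting preserves $\omega$--log--concavity and commutes with convolution. By Lemma \ref{basic} the domain of $\Lambda$ is open. Hence every interior point $x$ of the support of $f$ is the mean of a tilt $f_\lambda$, and $I_f=\infty$ at all other points. The relative entropy with respect to $f$ of any density with mean $x$ is at least $I_f(x)$, with equality for this tilt.

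The following statement takes the place of a local limit theorem.

\begin{Prop}\label{conv}
The convolution $p$ of any number of $\omega$--log--concave densities $f_1,\dots,f_n$ is $C$--log--concave.
\end{Prop}

\begin{proof}
Let $n\ge2$, so that $p$ is continuous. Suppose first that the $f_i$ are centered and that their covariances satisfy $\sum_i\Sigma_i=\Id$. We claim that
\begin{equation}\label{p0}
c\le p(0)\le\sup p\le C .
\end{equation}
By Lemma \ref{basic} there are constants $c_0$ and $\theta\le\frac12$ such that $f_i$ is the law of $\xi_iU_i+(1-\xi_i)R_i$. Here all variables are independent, $\xi_i$ is Bernoulli with parameter $\theta$, $U_i$ is uniform on $c_0E_{f_i}$, and $R_i$ is centered with density at most $2f_i$.

\emph{Upper bound.} Choose $v_1,\dots,v_d\in\bigcup_iE_{f_i}$ maximizing $|\det(v_1,\dots,v_d)|$. Let $J$ consist of at most $d$ indices whose ellipsoids contain these vectors, and put $\Sigma_J=\sum_{i\in J}\Sigma_i$. By Cramer's rule, every point of $\bigcup_iE_{f_i}$ is a combination of the $v_j$ with coefficients in $[-1,1]$. Hence $\Sigma_i\le d^2\Sigma_J$ for all $i$.

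For $i\in J$, bound $f_i$ by $e^\omega$ times a log--concave density. Given the $\xi_i$ and $R_i$ with $i\notin J$, the sum is then log--concave with covariance at least $cM$, where $M=\Sigma_J+\sum_{i\notin J}\xi_i\Sigma_i$. Therefore
\[
\sup p\le C\,\E(\det M)^{-1/2}=C\int\E e^{-u\cdot Mu}\,\dd u .
\]
Put $a=u\cdot\Sigma_Ju$ and $a_i=u\cdot\Sigma_iu$. Since $\E e^{-\xi_ia_i}\le e^{-\theta a_i/(1+a_i)}$, the integrand is at most
\[
\exp\Big(-a-\theta\,\frac{|u|^2-a}{1+d^2a}\Big)\le Ce^{-c|u|},
\]
as one sees by separating the cases $a\ge|u|/2$ and $a<|u|/2$.

\emph{Lower bound.} Let $\epsilon>0$. At most $d/\epsilon$ indices have $\tr\Sigma_i>\epsilon$. Condition on $\xi_i=1$ for all of them, an event of probability at least $\theta^{d/\epsilon}$. The matrix $M'=\sum_i\xi_i\Sigma_i$ then has mean at least $\theta\,\Id$, and its variance in the Hilbert--Schmidt norm is at most $d\epsilon$. So $M'\ge\frac\theta2\Id$ with probability at least $1-4d\epsilon/\theta^2$.

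Fix such a $\xi$. By Lemma \ref{basic}, the density of $\sum_i\xi_iU_i$ is at least $c_1$ on $c_1\B$, with $c_1$ independent of $\epsilon$. The sum $R=\sum_i(1-\xi_i)R_i$ is centered, with covariance at most $2\,\Id$, and the third absolute moments of its terms add up to at most $C\sqrt\epsilon$. Lindeberg's replacement argument, applied to a smooth bump supported in $c_1\B$, gives $\Prob(|R|\le c_1)\ge c_2-C\sqrt\epsilon$. Taking $\epsilon$ small proves \eqref{p0}.

\emph{Conclusion.} Return to general $f_i$, and let $O$ be the interior of the support of $p$. For $x\in O$, apply \eqref{p0}, after an affine change of variables, to the tilt $p_{\lambda(x)}$ with mean $x$. We get $p_{\lambda(x)}(y)\le Cp_{\lambda(x)}(x)$ for all $y$, that is,
\[
-\log p(y)\ge-\log p(x)+\lambda(x)\cdot(y-x)-\log C .
\]
The supremum over $x\in O$ of the right side is a convex function of $y$. On $O$ it lies between $-\log p-\log C$ and $-\log p$. Outside $O$ we have $p=0$.
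\end{proof}

\begin{Le}\label{cramer}
Let $f$ be centered and $\omega$--log--concave.
\begin{enumerate}
\item[(a)] For all $x$, $f(x)\ge c\,e^{-2I_f(x)}\sup f$.
\item[(b)] Let $g$ be a centered $\omega$--log--concave density, or $g\equiv1$. If $X$ has density proportional to $fg$, then $\E e^{cI_f(X)}\le C$.
\end{enumerate}
\end{Le}

\begin{proof}
Assume that $f$ has covariance $\Id$.

(a) Let $f_\lambda$ have mean $x$. Then $f(x)=e^{-I_f(x)}f_\lambda(x)\ge c\,e^{-I_f(x)}\sup f_\lambda$ by Lemma \ref{basic}. The entropy inequality gives $\int|y|f_\lambda(y)\,\dd y\le C(1+I_f(x))$. Hence $\sup f_\lambda\ge c(1+I_f(x))^{-d}\ge c\,e^{-I_f(x)}$.

(b) By Lemma \ref{basic}, $f\asymp e^{-W}$ and $g\asymp g(0)e^{-W'}$, where $W,W'$ are convex, vanish at $0$ and are at least $-C$. Moreover $W\le C$ on $c\B$. Put $U=W+W'$. It suffices to treat the probability measure $P$ with density proportional to $e^{-U}$. For $0\le s\le1$, convexity gives
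\[
U(sx)\le sU(x)\le U(x)+C(1-s).
\]
The first inequality, with $s=\frac12$, yields $\int e^{-U/2}\le2^d\int e^{-U}$. So $K=\{U\le t\}$ has $P(K)\ge1-2^de^{-t/2}$ for $t>0$. With $s=1-e^{-t}$ we then get
\[
P(sK)\ge s^de^{-C(1-s)}P(K)\ge1-Ce^{-t/2}.
\]
If $x\in sK$, then $W\le t+C$ on the ball $x+ce^{-t}\B$, by convexity. The uniform law on this ball has mean $x$, and its relative entropy with respect to $f$ is at most $(d+1)t+C$. Thus $P(I_f>(d+1)t+C)\le Ce^{-t/2}$.
\end{proof}

\section{The one--site marginals}

Let $\nu$ be as in Theorem \ref{main}, and let $\nu_i$ be the law of $\eta_i$.

\begin{Th}\label{key}
\begin{enumerate}
\item[(a)] For bounded $g_i$, $\ \var_\nu\big(\sum_ig_i(\eta_i)\big)\le C\sum_i\var_{\nu_i}(g_i)$.
\item[(b)] If $f_i\ge0$ and $\nu_i(f_i)\le1$ for all $i$, then $\nu\big(\prod_if_i(\eta_i)^c\big)\le C$.
\end{enumerate}
\end{Th}

We shall need the dual statements: for bounded $F$, nonnegative in the second line,
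\begin{align}
\sum_i\var_\nu\big(\nu(F\,|\,\eta_i)\big)&\le C\var_\nu(F),\label{dualv}\\
\sum_i\Ent_\nu\big(\nu(F\,|\,\eta_i)\big)&\le C\Ent_\nu(F)+C\nu(F).\label{duale}
\end{align}
To see this, put $f_i=\nu(F\,|\,\eta_i)$. The left side of \eqref{dualv} is the covariance of $F$ and $\sum_if_i$, so (a) and the Schwarz inequality apply. For \eqref{duale}, normalize $\nu(F)=1$ and apply the entropy inequality with $G=c\sum_i\log f_i$.

\subsection{Light and heavy sites}
Adding the same linear function to all the $V_i$ does not change $\nu$. After such a tilt and a translation of each spin, we may assume that the densities $\mu_i\propto e^{-V_i}$ are centered and that $\rho=0$. Let $\Sigma_i$ be the covariance of $\mu_i$, and put
\[
E_i=E_{\mu_i},\qquad\Sigma=\sum_i\Sigma_i,\qquad\|x\|=|\Sigma^{-1/2}x|,\qquad\ell_i=\tr(\Sigma^{-1}\Sigma_i).
\]
Thus $\sum_i\ell_i=d$. For a set $A$ of sites, let $\mu_A=\bigotimes_{i\in A}\mu_i$ and $S_A=\sum_{i\in A}\eta_i$. Let $p_A$ be the density of $S_A$ under $\mu_A$, and write $I_A=I_{p_A}$. We write $p$ for $p_{\{1,\dots,N\}}$, and $i$ for $\{i\}$ in subscripts.

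For a proper subset $A$, the law of $(\eta_i)_{i\in A}$ under $\nu$ has density $r_A=p_{A^c}(-S_A)/p(0)$ with respect to $\mu_A$. By Proposition \ref{conv}, every $\nu_i=r_i\mu_i$ is therefore $C$--log--concave. Proposition \ref{conv} and Lemma \ref{basic} also give a constant $c_*>0$ such that, whenever $\sum_{i\in A}\Sigma_i\le\frac12\Sigma$,
\begin{equation}\label{rA}
r_A\le C\ \text{ everywhere},\qquad r_A\ge c\ \text{ on }\{\|S_A\|\le c_*\}.
\end{equation}

Call $i$ \emph{light} if $\ell_i\le\epsilon_*$, and \emph{heavy} otherwise. By Lemma \ref{basic} we can fix $\epsilon_*=\epsilon_*(d,\omega)\le\frac14$ so that, for light $i$,
\begin{equation}\label{light}
E_i\cup\{\mu_i\ge e^{-\omega}\sup\mu_i\}\subset\{\|x\|\le c_*\}.
\end{equation}
The set $\cH$ of heavy sites has at most $d/\epsilon_*$ elements. Divide the set $\cL$ of light sites into at most $4d+1$ \emph{groups} $A$ with $\sum_{i\in A}\ell_i\le\frac12$. The bounds \eqref{rA} apply to each group and to each light site.

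\subsection{Proof of Theorem \ref{key}(a)}
Suppose first that each $\mu_i$ is even and satisfies $\mu_i\ge e^{-\omega}\sup\mu_i$ on $\{\mu_i>0\}$, and that the $g_i$ are odd. By \eqref{rA} and \eqref{light}, $\mu_i\le C\nu_i$ for light $i$. So for each group $A$,
\[
\nu\Big[\Big(\sum_{i\in A}g_i\Big)^2\Big]\le C\mu_A\Big[\Big(\sum_{i\in A}g_i\Big)^2\Big]
=C\sum_{i\in A}\mu_i(g_i^2)\le C\sum_{i\in A}\nu_i(g_i^2).
\]
The number of groups and heavy sites is bounded, so the Schwarz inequality gives
\begin{equation}\label{odd}
\nu\Big[\Big(\sum_ig_i\Big)^2\Big]\le C\sum_i\nu_i(g_i^2).
\end{equation}

In the general case take independent samples $\eta,\eta'$ of $\nu$, and set $m=(\eta+\eta')/2$, $w=(\eta-\eta')/2$. Define
\[
\hat\varphi_i(x)=\varphi_i(m_i+x)+\varphi_i(m_i-x),\qquad
\hat\psi_i(x)=\psi_i(m_i+x)+\psi_i(m_i-x).
\]
Given $m$, the law of $w$ is canonical with potentials $\hat\varphi_i+\hat\psi_i$ and density $0$. Let $e_i=\hat\varphi_i(w_i)+\zeta_i$, with independent standard exponential variables $\zeta_i$. Given $(m,e)$, the law of $w$ is canonical with one--site densities proportional to
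\[
e^{-\hat\psi_i}\,\mathbf 1_{\{\hat\varphi_i\le e_i\}} .
\]
Almost surely, each $\{\hat\varphi_i\le e_i\}$ is a bounded symmetric convex set with nonempty interior. Also $\hat\psi_i$ is even, with values in $[0,2\omega]$. Hence \eqref{odd}, with $2\omega$ for $\omega$, applies conditionally to the odd functions $g_i(m_i+x)-g_i(m_i-x)$. Averaging over $(m,e)$ gives
\[
\E\Big[\Big(\sum_i\big(g_i(\eta_i)-g_i(\eta_i')\big)\Big)^2\Big]\le C\sum_i\E\big[(g_i(\eta_i)-g_i(\eta_i'))^2\big],
\]
which is (a). \qed

\subsection{Proof of Theorem \ref{key}(b)}
Call a random variable $X\ge0$ \emph{tame} if $\E X^c\le C$, with constants depending only on $d$ and $\omega$. By H\"older's inequality, a product of a bounded number of fixed positive powers of tame variables is tame. We must show that $\prod_if_i$ is tame under $\nu$, and we may discard the heavy sites.

Let $T=\{i\in\cL:\|\eta_i\|>c_*\}$. Let $b_i(x)=1/r_i(x)$ if $\|x\|\le c_*$, and $b_i(x)=1$ otherwise. Then, $\nu$--almost surely,
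\begin{equation}\label{three}
\prod_{i\in\cL}f_i=\prod_{i\in\cL}(f_ir_i)\cdot\prod_{i\in\cL}b_i\cdot\prod_{i\in T}\frac1{r_i}.
\end{equation}
For a group $A$, \eqref{rA} gives $\nu(\prod_Af_ir_i)\le C\prod_A\mu_i(f_ir_i)\le C$. So the first factor is tame.

Using $\frac1r-1=\frac{(r-1)^2}r+(1-r)$, $\mu_i(r_i)=1$ and \eqref{rA}, we find
\[
\mu_i(b_i)-1\le C\mu_i\big[(r_i-1)^2\big]+\mu_i\big[r_i-1;\ \|x\|>c_*\big]\le C\mu_i\big[(r_i-1)^2\big]+C\ell_i .
\]
In $L^2(\mu_A)$, the functions $r_i-1$ are the projections of $r_A-1$ on mutually orthogonal subspaces. Hence $\sum_A\mu_i[(r_i-1)^2]\le C$, and $\nu(\prod_Ab_i)\le C\prod_A\mu_i(b_i)\le C$. So the second factor is tame.

For the third factor, Lemma \ref{cramer}(a) and Proposition \ref{conv} give
\begin{equation}\label{rI}
1/r_i(\eta_i)\le C\exp\big(2I_{i^c}(-\eta_i)\big),\qquad i\in\cL .
\end{equation}
Fix $\eta\in\Omega$. Partition the sites into blocks: the singletons of $T\cup\cH$, and the nonempty sets $A\setminus T$, with $A$ a group. We claim that
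\begin{equation}\label{cara}
\sum_{i\in T}I_{i^c}(-\eta_i)\le d\sum_{\text{blocks }B}I_B(S_B).
\end{equation}
The cone $\{(t_B):t_B\ge0,\ \sum_Bt_BS_B=0\}$ contains $(1,\dots,1)$. Its extreme rays have at most $d+1$ nonzero coordinates. So $(1,\dots,1)=\sum_kt^k$, where each $t^k$ is in the cone and has at most $d+1$ nonzero coordinates. For $i\in T$, let $s_{iB}\in[0,1]$ be the sum of $t^k_B$ over those $k$ with $t^k_{\{i\}}>0$. Then
\[
-\eta_i=\sum_{B\ne\{i\}}s_{iB}S_B,\qquad \sum_{i\in T:\,\{i\}\ne B}s_{iB}\le d\quad\text{for every }B .
\]
Logarithmic Laplace transforms add under convolution, and $I_B$ is convex with $I_B(0)=0$. Hence
\[
I_{i^c}(-\eta_i)\le\sum_{B\ne\{i\}}I_B(s_{iB}S_B)\le\sum_{B\ne\{i\}}s_{iB}I_B(S_B).
\]
Summing over $i\in T$ proves \eqref{cara}.

By \eqref{rI} and \eqref{cara}, it remains to prove that $e^{I_j(\eta_j)}$ is tame for heavy $j$, and that
\[
X_A=e^{I_{A\setminus T}(S_{A\setminus T})}\prod_{j\in A\cap T}e^{1+I_j(\eta_j)}
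\]
is tame for each group $A$; here $I_\emptyset=0$. The first assertion is Lemma \ref{cramer}(b) with $f=\mu_j$ and $g(x)=p_{j^c}(-x)$. For the second, the same lemma with $g\equiv1$, the Schwarz inequality and the bound $\mu_j(\|x\|^4)\le C\ell_j^2$ give, for small $c$,
\[
\mu_j\big[e^{c(1+I_j)};\ \|x\|>c_*\big]\le C\ell_j,\qquad \mu_B\big[e^{cI_B(S_B)}\big]\le C\quad\text{for all }B\subset A .
\]
The variable $X_A$ depends only on the spins in $A$. Summing over the possible values $D$ of $A\cap T$, we obtain
\[
\nu(X_A^c)\le C\mu_A(X_A^c)\le C\sum_{D\subset A}\prod_{j\in D}C\ell_j\le C .\qed
\]

\subsection{Adding Gaussian noise}
The measure $\nu$ is singular with respect to the product of its marginals. Noise of variance $\kappa$ removes this singularity, uniformly in $N$.

\begin{Le}\label{noise}
Let $\eta$ have law $\nu$, and let $Z$ be an independent standard Gaussian vector in $(\R^d)^N$. Let $\tilde\nu$ be the law of $\eta+\sqrt\kappa Z$, and let $\pi=\bigotimes_i\tilde\nu_i$ be the product of its one--site marginals. Then $\tilde\nu(S)\le C\pi(S)^c$ for every Borel set $S$.
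\end{Le}

\begin{proof}
It suffices to show that $\dd\tilde\nu/\dd\pi$ is tame under $\tilde\nu$. Indeed, we then have $\tilde\nu(S)\le t\,\pi(S)+Ct^{-c}$, and we take $t=\pi(S)^{-1/2}$.

By scaling, assume $\kappa=1$. We identify measures with their densities, and denote by $\mathcal G$ convolution with the standard Gaussian on $\R^d$. For light $i$, \eqref{rA}, \eqref{light} and Lemma \ref{basic} show that $\nu_i$ dominates a constant multiple of the uniform law on $cE_i$. Together with $\nu_i\le C\mu_i$, this gives
\begin{equation}\label{small}
\Sigma_i\le C\Cov(\nu_i)\le C\,\Id,\qquad\tilde\nu(|y_i|^2)\le C,\qquad i\in\cL .
\end{equation}
Define probability densities by $q_i=\mathcal G\mu_i$ for $i\in\cL$, and $q_i(y)\propto(1+|y-\nu(\eta_i)|)^{-d-1}$ for $i\in\cH$. With $\tilde\nu_\cL$ the marginal on the light sites,
\[
\frac{\tilde\nu}{\pi}=\frac{\tilde\nu}{\tilde\nu_\cL}\cdot\prod_{i\in\cH}\frac1{q_i}\cdot\prod_{i=1}^N\frac{q_i}{\tilde\nu_i}\cdot\frac{\tilde\nu_\cL}{\prod_{i\in\cL}q_i}.
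\]
The first factor is a mixture of standard Gaussian densities, hence at most $1$. The second is tame because $\kappa=1$. For the third, put $f_i=\mathcal G(q_i/\tilde\nu_i)$, so that $\nu_i(f_i)=1$. By Jensen's inequality and Theorem \ref{key}(b), for small $c$,
\[
\tilde\nu\Big[\prod_i(q_i/\tilde\nu_i)^c\Big]\le\nu\Big[\prod_if_i^c\Big]\le C .
\]

The last factor equals $p^y(0)/p(0)$. Here $p^y$ is the convolution of the $\mu_i$, $i\in\cH$, and of the densities $\mu_i^y(x)\propto\mu_i(x)e^{-|x-y_i|^2/2}$, $i\in\cL$. Put $L_i=1+|y_i|^2$ for $i\in\cL$, and $L_i=1$ for $i\in\cH$. We claim that
\begin{equation}\label{post}
\Cov(\mu_i^y)\ge cL_i^{-2}\Sigma_i,\qquad i\in\cL .
\end{equation}
The convex function $U(x)=\varphi_i(x)-\varphi_i(0)+\frac12|x-y_i|^2$ is at least $-C$ everywhere. By \eqref{small} it is at most $CL_i$ on $cE_i$. If $U(x^*)\le\inf U+1$, convexity gives $U\le\inf U+C$ on $(1-L_i^{-1})x^*+cL_i^{-1}E_i$. Thus $\mu_i^y\ge c\sup\mu_i^y$ on this ellipsoid, and \eqref{post} follows from the last assertion of Lemma \ref{basic}.

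Proposition \ref{conv} and Lemma \ref{basic} now give
\[
\frac{p^y(0)}{p(0)}\le C\det\Big(\sum_iL_i^{-2}\,\Sigma^{-1/2}\Sigma_i\Sigma^{-1/2}\Big)^{-1/2}\le C\prod_iL_i^{\ell_i}\le C\Big(\sum_i\frac{\ell_i}dL_i\Big)^d .
\]
For the middle inequality, diagonalize the matrix and apply concavity of the logarithm to each eigenvalue, using $\sum_i\Sigma^{-1/2}\Sigma_i\Sigma^{-1/2}=\Id$. The right side is tame by \eqref{small}.
\end{proof}

\section{Proof of Theorem \ref{main}}

The lower bounds in \eqref{maineq} follow by applying the Poincar\'e inequality and Herbst's argument to the coordinates of $\eta_i$. We prove the upper bounds, starting with the last assertion of the theorem.

\begin{Prop}\label{unif}
If all the functions $\varphi_i-\frac\delta2|x|^2$ are convex, then $\alpha(\nu)\le C/\delta$.
\end{Prop}

\begin{proof}
Attach independent rate--one exponential clocks to the sites, independently of $\eta$. Let $R_s$ be the set of sites whose clock has rung by time $s$. For bounded $F\ge0$ set
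\[
e(R)=\nu\big[\Ent(F\,|\,\eta_R)\big],\qquad h(s)=\E\,e(R_s),
\]
where $\Ent(F\,|\,\eta_R)$ is the entropy under $\nu(\cdot\,|\,\eta_R)$. If $|R^c|\ge2$, this conditional law is almost surely a canonical measure with potentials in $\cV_\omega$. Otherwise it is a point mass. The chain rule for entropy and \eqref{duale}, applied to the conditional law, give
\[
-h'(s)=\E\sum_{i\notin R_s}\big(e(R_s)-e(R_s\cup\{i\})\big)\le C\big(h(s)+\nu(F)\big).
\]
Hence $\Ent_\nu(F)=h(0)\le C\,h(\omega)+C\nu(F)$.

Declare free all sites outside $R_\omega$. In addition, declare each $i\in R_\omega$ free, independently, with probability
\[
\frac{e^{\psi_i(\eta_i)-\omega}-e^{-\omega}}{1-e^{-\omega}}
\]
(if $\omega=0$, then $R_\omega$ is empty). Let $B$ be the set of free sites, and let $Y=(B,\eta_{B^c})$. Since $Y$ is a function of $(R_\omega,\eta_{R_\omega})$ and of independent randomness, $h(\omega)\le\E\Ent(F\,|\,Y)$. Thus
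\begin{equation}\label{fe}
\Ent_\nu(F)\le C\,\E\Ent(F\,|\,Y)+C\nu(F).
\end{equation}
The same argument, with \eqref{dualv} in place of \eqref{duale}, gives
\begin{equation}\label{fv}
\var_\nu(F)\le C\,\E\var(F\,|\,Y).
\end{equation}

Given $\eta$, the sites are free independently, with probabilities $e^{\psi_i(\eta_i)-\omega}$. By Bayes' formula, the law of $\eta_B$ given $Y$ has density proportional to
\[
\prod_{i\in B}e^{-V_i(\eta_i)}e^{\psi_i(\eta_i)-\omega}\ \propto\ \exp\Big(-\sum_{i\in B}\varphi_i(\eta_i)\Big)
\]
on the affine space where $\sum_B\eta_i$ is fixed. By the Bakry--\'Emery criterion, its Poincar\'e and logarithmic Sobolev constants are at most $1/\delta$ and $2/\delta$. The gradient along this space is a projection of $\nabla F$. So \eqref{fv} gives $\gamma(\nu)\le C/\delta$, and \eqref{fe} gives $\Ent_\nu(F^2)\le C\delta^{-1}\cE(F)+C\nu(F^2)$. We conclude by \eqref{roth}.
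\end{proof}

We now drop uniform convexity. Let $Z,Z'$ be standard Gaussian vectors in $(\R^d)^N$, with $\eta,Z,Z'$ independent.

\begin{Le}\label{hwi}
Let $F$ be bounded and Lipschitz, with $a=\nu(F^2)>0$, and let $s>0$. There is a random variable $D=D(\eta,Z)\ge0$ such that
\begin{equation}\label{hwieq}
\Ent_\nu(F^2)\le C(\kappa+s)\,\cE(F)+\frac a{24}+\frac1{2s}\E\big[F^2D^2\big],
\end{equation}
and, for all $r>0$,
\begin{equation}\label{tails}
\Prob(D>r)\le Ce^{-cr/\sqrt\kappa},\qquad\Prob(D>r)\le Ce^{-cr^2/\tau}.
\end{equation}
\end{Le}

\begin{proof}
Put $\tilde\eta=\eta+\sqrt\kappa Z$, $Y=\tilde\eta+\sqrt sZ'$ and $u(y)=\E[F^2\,|\,Y=y]$. Given $Y$, the law of $\eta$ is canonical with potentials $V_i(x)+|x-Y_i|^2/(2\kappa+2s)$. Proposition \ref{unif} and the chain rule give
\[
\Ent_\nu(F^2)\le C(\kappa+s)\,\cE(F)+\E\big[F^2\log(u(Y)/a)\big].
\]
Let $Qu(y)=\E u(y+\sqrt sZ')$ and $M=\{Qu\le e^{1/24}a\}$. Since $\tilde\nu(Qu)=a$, Markov's inequality gives $\tilde\nu(M)\ge1-e^{-1/24}$. The entropy inequality for two Gaussians of variance $s$ yields
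\[
\E\log u(y+\sqrt sZ')\le\log Qu(y')+\frac{|y-y'|^2}{2s}.
\]
Take $y=\tilde\eta$ and optimize over $y'\in M$. This proves \eqref{hwieq} with $D=\operatorname{dist}(\tilde\eta,M)$.

Each $\nu_i$ is $C$--log--concave. By \eqref{bob} and tensorization, $\bigotimes_i\nu_i$ has Poincar\'e constant at most $C\kappa$ and logarithmic Sobolev constant at most $C\tau$. The same then holds for its convolution $\pi$ with the law of $\sqrt\kappa Z$. Lemma \ref{noise} gives $\pi(M)\ge c$. By concentration, the Lipschitz function $\operatorname{dist}(\cdot,M)$ satisfies \eqref{tails} under $\pi$. A second use of Lemma \ref{noise} transfers these bounds to $\tilde\nu$.
\end{proof}

\emph{The Poincar\'e inequality.} Let $F$ be Lipschitz, with $0\le F\le1$ and $b=\nu(F>0)\le\frac12$. We claim that
\begin{equation}\label{cap}
a=\nu(F^2)\le\frac b8+C\kappa\,\cE(F).
\end{equation}
We may assume $a>b/8$. Put $L=\log(e/a)$, so that $1\le L\le6\log(1/b)$. Jensen's inequality gives $\Ent_\nu(F^2)\ge a\log(1/b)\ge aL/6$. By \eqref{tails},
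\[
\E[F^2D^2]\le\int_0^\infty2r\min\big(a,Ce^{-cr/\sqrt\kappa}\big)\,\dd r\le C_1\kappa aL^2,
\]
with $C_1=C_1(d,\omega)$. Taking $s=12C_1\kappa L$ in \eqref{hwieq}, we get $aL/6\le C\kappa L\,\cE(F)+aL/12$. This proves \eqref{cap}.

We finish with the usual dyadic truncation. Let $G\ge0$ be bounded and Lipschitz, with $\nu(G>0)\le\frac12$. For $k\in\mathbb Z$ put $b_k=\nu(G>2^k)$ and $F_k=\min\{1,2^{-k}(G-2^k)_+\}$. By \eqref{cap},
\[
b_{k+1}\le b_k/8+C\kappa\,\cE(F_k),\qquad\text{while}\qquad\sum_k4^k\cE(F_k)\le\cE(G).
\]
Multiplying by $4^{k+1}$ and summing, we see that the finite sum $S=\sum_k4^kb_k$ satisfies $S\le S/2+C\kappa\,\cE(G)$. Hence $\nu(G^2)\le4S\le C\kappa\,\cE(G)$. Apply this to the positive and negative parts of $F-m$, where $F$ is any bounded Lipschitz function and $m$ is a median of $F$. It follows that $\gamma(\nu)\le C\kappa$.

\medskip
\emph{The logarithmic Sobolev inequality.} Suppose $\tau<\infty$. By \eqref{tails}, $\E e^{cD^2/\tau}\le C$. The entropy inequality then gives
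\[
\E[F^2D^2]\le C_2\tau\big(\Ent_\nu(F^2)+a\big),
\]
with $C_2=C_2(d,\omega)$. With $s=C_2\tau$, \eqref{hwieq} becomes $\Ent_\nu(F^2)\le C\tau\,\cE(F)+C\nu(F^2)$. Since $\gamma(\nu)\le C\kappa\le C\tau$, \eqref{roth} gives $\alpha(\nu)\le C\tau$. \qed

\section{Identical potentials}

\begin{proof}[Proof of Corollary \ref{hom}]
In the notation of Section 3, each $\mu_i$ is the centered translate of $\mu_\rho$, and $\Sigma_1=\Sigma/N\le\Sigma/2$. By \eqref{rA}, $\nu_1\le C\mu_1$ everywhere and $\nu_1\ge c\mu_1$ on $c_*E_1$. With Lemma \ref{basic} this gives $\kappa\asymp\tr\Sigma_1=\sigma_\rho^2$, and Theorem \ref{main} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{char}]
Proposition \ref{unif} gives (iv)$\Rightarrow$(i), and (i)$\Rightarrow$(ii)$\Rightarrow$(iii) is clear. Assume (iii). In this proof constants may depend on $V$, but not on $\rho$. Bounded perturbations affect neither (iii) nor (iv), so we may assume that $V+k|x|^2$ is convex.

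Fix $\rho$ and put $W(h)=V(\rho+h)+V(\rho-h)-2V(\rho)$. The function $W+2k|h|^2$ is convex, even and zero at the origin, so $W\ge-2k|h|^2$. The probability measure $P\propto e^{-W}$ is even, and by (iii) its Poincar\'e constant is bounded. Hence $P(|x|\ge r)\le Ce^{-cr}$, and $P(R\B)\ge\frac12$ for some $R\ge1$ independent of $\rho$.

Let $|h|\ge R$ and $t=(2|h|)^{-2}$. For $x\in R\B$, the point $z=(1-t)h+tx$ satisfies $|z|\ge|h|/2$ and
\[
W(z)\le(1-t)W(h)+tW(x)+2kt|h-x|^2\le(1-t)W(h)+W(x)+C .
\]
Integrating over $x\in R\B$ gives
\[
Ce^{-c|h|/2}\ge P(|z|\ge|h|/2)\ge c\,t^de^{-(1-t)W(h)} .
\]
So there is $L$, independent of $\rho$, such that
\begin{equation}\label{second}
V(\rho+h)+V(\rho-h)-2V(\rho)\ge1\qquad\text{for all }\rho\text{ and all }|h|\ge L .
\end{equation}

For each $x$, a subgradient of $V+k|\cdot|^2$ provides a vector $\xi_x$ such that
\[
v_x(h):=V(x+h)-V(x)-\xi_x\cdot h\ge-k|h|^2\qquad\text{for all }h .
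\]
If $|h|\ge L$, write $h=jh'$ with $j$ a positive integer and $L\le|h'|\le2L$. Summing \eqref{second} along the progression $x,x+h',\dots,x+jh'$ gives
\[
v_x(h)\ge j\,v_x(h')+\tfrac12j(j-1)\ge\tfrac14j^2-C .
\]
Thus $v_x(h)\ge\delta|h|^2-C$ for all $x$ and $h$, with $\delta=(4L)^{-2}$. Define
\[
\varphi(y)=\sup_x\big\{V(x)+\xi_x\cdot(y-x)+\delta|y-x|^2\big\}.
\]
Then $\varphi-\delta|y|^2$ is a supremum of affine functions, and $V\le\varphi\le V+C$. This is (iv).
\end{proof}

\section{Ginzburg--Landau processes}

Let $G$ be a connected graph on $\{1,\dots,N\}$, and let $\lambda_G$ be the smallest nonzero eigenvalue of its Laplacian. The Ginzburg--Landau process on $G$ is the diffusion on $\Omega$, reversible for $\nu$, with Dirichlet form
\[
\cD_G(F)=\sum_{\{i,j\}\text{ edge of }G}\nu\big(|\partial_iF-\partial_jF|^2\big),
\]
where $\partial_i$ is the gradient in $\eta_i$. For a box of side $L$ in a lattice $\mathbb Z^n$ one has $\lambda_G=4\sin^2(\pi/2L)$, which is of order $L^{-2}$.

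\begin{Cor}
If all $V_i\in\cV_\omega$, then
\[
\var_\nu(F)\le\frac{C\kappa}{\lambda_G}\,\cD_G(F),\qquad\Ent_\nu(F^2)\le\frac{C\tau}{\lambda_G}\,\cD_G(F).
\]
If the $\varphi_i-\frac\delta2|x|^2$ are convex, $\kappa$ and $\tau$ may be replaced by $1/\delta$. If the $V_i$ coincide, the spectral gap satisfies
\[
\inf_F\frac{\cD_G(F)}{\var_\nu(F)}\asymp\frac{\lambda_G}{\sigma_\rho^2}.
\]
\end{Cor}

\begin{proof}
The components of the tangential gradient add up to zero, so $\cD_G\ge\lambda_G\,\cE$. The inequalities, and the lower bound on the gap, now follow from Theorem \ref{main} and Corollary \ref{hom}.

For the upper bound on the gap, take $F=\sum_ia_i\,e\cdot\eta_i$. Here $a$ is a unit eigenvector for $\lambda_G$, and $e$ is a unit vector maximizing $\var_\nu(e\cdot\eta_1)$. Then $\cD_G(F)=\lambda_G$. Exchangeability and the conservation law give $\var_\nu(F)=\frac N{N-1}\var_\nu(e\cdot\eta_1)\ge\kappa/d\ge c\sigma_\rho^2$.
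\end{proof}

\end{document}
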